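# Infinite energy cascade from longitudinal to torsional modes in a partially hinged plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rectangular plate with two hinged and two free edges is a standard model for a bridge deck. We study its undamped and unforced nonlocal evolution above the first buckling load. We show that, after a small analytic perturbation, a longitudinal simple mode of small energy can lose almost all of it, for good, to torsional modes whose frequency tends to infinity. Every Sobolev norm above the energy norm then grows like a power of time, and the orbit is not relatively compact in the energy space. The same growth occurs for the classical extensible beam. The energy can also be delivered to a prescribed torsional mode, with respect to which the simple mode is linearly stable.

## 1. Introduction

The deck of a suspension bridge is often described as a plate $\Omega=(0,\pi)\times(-l,l)$, attached to the ground along its short sides and free along the other two. In Berger's approximation, with neither damping nor load, its vertical displacement solves

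$$
\begin{cases}
U_{tt}+\Delta^2U+\big(P-S\int_\Omega U_x^2\big)U_{xx}=0&\text{in }\Omega,\\
U=U_{xx}=0&\text{for }x\in\{0,\pi\},\\
U_{yy}+\sigma U_{xx}=U_{yyy}+(2-\sigma)U_{xxy}=0&\text{for }y=\pm l .
\end{cases}\tag{1}
$$

Here $\sigma\in(0,1/2)$ is the Poisson ratio, $S>0$ measures the resistance to stretching and $P$ is the axial compression.

Ferreira, Gazzola and Moreira dos Santos [9] used (1) to ask whether the structure alone can turn a longitudinal oscillation into a torsional one, the change that preceded the collapse of the Tacoma Narrows Bridge. Following Cazenave and Weissler [5], they gave criteria for the linear stability of one mode with respect to another. Related results are in [3, 11, 22]. Such criteria tell when a small component starts to grow. They do not tell how much energy it receives, or whether it keeps it.

Our first aim is to prove that the change can be almost complete and irreversible. Above the first buckling load we construct solutions whose energy leaves a longitudinal mode and escapes to infinite frequency through torsional modes. Our second aim is to send the energy to one prescribed torsional mode. The results are stated in Section 3, after the spectral facts of Section 2, and proved in Sections 4–6.

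The first result also answers, for (1) and for the extensible beam, Bourgain's question [4] on unbounded Sobolev orbits of Hamiltonian equations. For the cubic Schrödinger equation on the torus, large finite growth was obtained in [8]. Unbounded orbits are known for modified nonlinearities [17] and for the Szegő equation [13], and were recently constructed by Chen for the half-wave and cubic Schrödinger equations [6, 7]. For beams, global smooth solutions go back to Ball [2], and chaotic motions were found by Holmes and Marsden [18], Yagasaki [25] and Giuliani, Guardia, Martín and Pasquali [15]. Ghisi and Gobbino [14] obtained blow-up for a forced Kirchhoff equation with a specially built nonlinearity. To our knowledge, no unbounded orbit was known for (1) or for the extensible beam.

The mechanism is the following. The buckling mode has an orbit homoclinic to the flat state, and our solutions follow it infinitely many times. The instants of these excursions can be chosen with much freedom, so they serve as a control. This idea comes from Arnold diffusion [1, 12], and the description of one excursion by linear scattering from Lerman [21] and Grotta Ragazzo [16]. High modes with wave numbers $k$ and $Dk$ are close to a $1:D^2$ resonance, so energy can pass from one to the other in a time polynomial in $k$. The main difficulty is that one control must steer infinitely many such resonances at once, while keeping small, forever, all the modes left behind.

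## 2. Longitudinal and torsional eigenfunctions of high frequency

With the boundary conditions in (1), $\Delta^2$ has an orthonormal basis of eigenfunctions $w_{mi}=\varphi_{m,i}(y)\sin(mx)$, with eigenvalues $\lambda_{m,i}=m^2\Lambda_{m,i}$; see [9, 10]. We call $m$ the *wave number*. The eigenfunction is *longitudinal* if $\varphi_{m,i}$ is even and *torsional* if it is odd. The first buckling load is $\Lambda_1=\Lambda_{1,1}$. For $U=\sum u_{mi}(t)w_{mi}$, problem (1) reads

$$
u_{mi}''+(\lambda_{m,i}-Pm^2)u_{mi}+Sm^2\Big(\sum n^2u_{nk}^2\Big)u_{mi}=0 .\tag{2}
$$

By [9, Theorems 3 and 7], data of finite energy give a unique global solution, and components with zero data stay zero. The conserved energy is

$$
\sum E_{mi}+\frac S4\Big(\sum m^2u_{mi}^2\Big)^2,\qquad E_{mi}=\tfrac12\big(u_{mi}'^2+(\lambda_{m,i}-Pm^2)u_{mi}^2\big).
$$

A nonzero solution whose only component is $u_{mi}$ is an *$(m,i)$-simple mode*. We measure $(U,U_t)$ in the Sobolev scale $H^s\times H^{s-2}$ attached to the boundary conditions:

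$$
|U(t)|_s^2=\sum\big(\lambda_{m,i}^{s/2}u_{mi}^2+\lambda_{m,i}^{s/2-1}u_{mi}'^2\big).
$$

Conservation of energy keeps $|U(t)|_2$ bounded.

The cascade runs along the edge waves of Konenkov [19].

**Lemma 1.** *There is $\varkappa\in(1-\sigma,1)$ such that, for every large $k$, there are a longitudinal and a torsional eigenfunction with wave number $k$ and eigenvalue $\varkappa^2k^4+o(1)$.*

*Proof.* Let $\lambda=\rho^2k^4$ with $1-\sigma<\rho<1$. Take for $\varphi$ a combination of the two functions $\cosh(ky\sqrt{1\pm\rho})$, or of the two functions $\sinh(ky\sqrt{1\pm\rho})$. The conditions at $y=\pm l$ have a nontrivial solution exactly when

$$
\sqrt{\frac{1-\rho}{1+\rho}}\Big(\frac{\rho+1-\sigma}{\rho-1+\sigma}\Big)^2=\Big(\frac{\tanh(kl\sqrt{1+\rho})}{\tanh(kl\sqrt{1-\rho})}\Big)^{\pm1},
$$

with the exponent $+1$ in the even case. The left side goes from $+\infty$ to $0$ with negative derivative, so it equals $1$ at a single point $\varkappa$. Near $\varkappa$ the right side tends to $1$ exponentially fast in $k$. Hence there is a root exponentially close to $\varkappa$. ∎

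## 3. Transfer of energy and growth of Sobolev norms

We call a positive integer $k$ *reflecting* if $2k^2\ne j(j+1)$ for every integer $j$. The exceptions $1,6,35,204,\dots$ have density zero. They are the integers whose squares are endpoints of the stability intervals of [5, 9].

**Theorem 2 (Infinite cascade).** *Let $w_{mi}$ be longitudinal, with $m$ reflecting. For every $P\in(\Lambda_1,\Lambda_{m,i})$ outside a countable set and every $r\ge3$, there is $\alpha>0$ with the following property. Let $0<\eta<1/4$, and let $\overline U$ be an $(m,i)$-simple mode of sufficiently small energy $E$. Then (1) has a solution $U$ with real analytic data such that $|(U-\overline U)(0)|_r\le E$ and:*

*i) for every $s>2$ there are $c_s,C_s>0$ with*

$$
c_s\,t^{\alpha(s-2)}\le|U(t)|_s\le C_s\,t^{(s-2)/2}\qquad\text{for all }t\ge1;\tag{3}
$$

*ii) for every $K$,*

$$
\liminf_{t\to\infty}\sum_{w_{nk}\ \mathrm{torsional},\ n>K}E_{nk}(t)\ge(1-\eta)E .\tag{4}
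$$

*In particular, the orbit of $U$ is not relatively compact in the energy space.*

The simple mode has size of order $\sqrt E$, so the perturbation is much smaller than the mode. The upper bound in (3) holds for every solution with $|U(0)|_s<\infty$. Thus a power of $t$ with exponent proportional to $s-2$ is the true order of the fastest growth.

**Theorem 3 (Extensible beam).** *For every $P>1$ outside a countable set, the problem*

$$
u_{tt}+u_{xxxx}+\Big(P-S\int_0^\pi u_x^2\Big)u_{xx}=0,\qquad u=u_{xx}=0\ \text{ for }x\in\{0,\pi\},\tag{5}
$$

*has solutions that satisfy (3) and whose orbits are not relatively compact in $H^2\times L^2$. Their data are real analytic and can be taken arbitrarily small in any given Sobolev norm.*

**Theorem 4 (Transfer to a prescribed mode).** *Let $m,n$ be reflecting, let $\Lambda_1<P<\min\{\Lambda_{m,i},\Lambda_{n,k}\}$, and assume that*

$$
\frac nm\sqrt{\frac{\Lambda_{n,k}-P}{\Lambda_{m,i}-P}}\notin\mathbb Q .
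$$

*Given $0<\eta<1/4$, there is $C$ with the following property. Let $\overline U$ be an $(m,i)$-simple mode of sufficiently small energy $E$, and let $0<\epsilon\le E^3$. Then there is a solution with $|(U-\overline U)(0)|_2\le E$ and $E_{nk}(0)=\epsilon$, and there are times $s_p\to\infty$ with gaps at most $C|\log E|$, such that*

$$
E_{nk}(s_p)\ge(1-\eta)E\qquad\text{whenever }s_p\ge C|\log E|\,|\log\epsilon| .
$$

The wave numbers $m=9,10$ and $n=2$ reported at Tacoma are reflecting. Under the hypotheses of Theorem 4, $\overline U$ is $(n,k)$ linearly stable by [9, Theorem 14]. Theorem 4 involves three modes only, and is close in spirit to the heteroclinic motions of the buckled beam found in [25].

**Remark 5.** The solutions are special ones, and their buckling component makes excursions of size independent of $E$. The assumption $P>\Lambda_1$ is essential to the proofs, and the case $P\le\Lambda_1$ is left open. We have not optimized $\alpha$; for $r=3$ the proof gives $1/120000$.

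## 4. Proof of the transfer to a prescribed mode

The lemmas of this section serve for all three theorems. Rescaling $U$, we take $S=1$, and we write $a$ for the energy of $\overline U$. Put

$$
b=\sqrt{P-\Lambda_1},\qquad Y(t)=\sqrt2\,b\operatorname{sech}(bt),\qquad L=\frac8b\log\frac1a .
$$

We keep the component $v=u_{11}$ and finitely many others, $u_j$, with wave numbers $k_j$ and frequencies $\omega_j=(\lambda_j-Pk_j^2)^{1/2}>0$. One or two of them are fixed and are called *low*; the index $*$ denotes the low mode $(m,i)$. The others are called *high*. We assume that the numbers $\kappa_j=k_j^2/\omega_j$ are bounded.

Constants $C$ and symbols $O(\cdot)$ are uniform in $a$, in time, and in the number and the index of the high modes. The symbol $o(1)$ refers to $a\to0$, with the same uniformity.

With $q_j=\sqrt{\omega_j}\,u_j$, system (2) becomes

$$
v''=(b^2-c)v,\quad q_j'=\omega_jp_j,\quad p_j'=-(\omega_j+\kappa_jc)q_j,\qquad c=v^2+f,\quad f=\sum\kappa_jq_j^2 .\tag{6}
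$$

Write $q_j-\mathrm ip_j=\sqrt{2I_j}\,e^{\mathrm i\phi_j/2}$ and $E_j=\omega_jI_j$. The Hamiltonian is $H=\frac12(v'^2-b^2v^2)+\sum E_j+\frac14c^2$, and

$$
(\log I_j)'=\kappa_jc\sin\phi_j,\qquad \phi_j'=2\omega_j+\kappa_jc(1+\cos\phi_j).\tag{7}
$$

For later use we fix $\mu>0$ and add two passive unknowns, vanishing at $t=0$:

$$
\Phi'=\mu(P-c),\qquad W'=P^{-1}c\,e^{\mathrm i\Phi}.
$$

Let $\xi$ be the vector of all the quantities $\log I_j$, $\phi_j-2\omega_jt$, $\Phi-\mu Pt$ and $W$, with the maximum norm. Then

$$
\xi'=c\,\mathcal V(t,\xi),\qquad|\mathcal V|+|\partial_\xi\mathcal V|\le C .\tag{8}
$$

**The scattering problem.** By this we mean (8) with $c$ replaced by $Y^2(t-\tau)$. Each $q_j$ then solves the Pöschl–Teller equation $q''+(\omega_j^2+k_j^2Y^2(t-\tau))q=0$. By [20, §25, Problem 4], the ratio of its reflection and transmission coefficients is $\rho_j^2$, where

$$
\rho_j=\frac{\big|\cos\big(\frac\pi2\sqrt{8k_j^2+1}\big)\big|}{\sinh(\pi\omega_j/b)} .
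$$

Consequently, if $\phi_j-2\omega_j(t-\tau)\to\vartheta$ as $t\to-\infty$, then for a constant $\vartheta_j^\sharp$,

$$
\frac{I_j(+\infty)}{I_j(-\infty)}-1=\mathfrak m_j(\vartheta):=2\rho_j^2+2\rho_j\sqrt{1+\rho_j^2}\,\cos(\vartheta-\vartheta_j^\sharp).\tag{9}
$$

If $k_j$ is reflecting, then $8k_j^2+1$ is not a square. So the numerator of $\rho_j$ is at least $1/(Ck_j)$, and $\mathfrak m_j$ has simple zeros.

Similarly, if $\Phi-\mu P(t-\tau)\to\Theta$ at $-\infty$, the total change of $W$ is $Me^{\mathrm i\Theta}$, where

$$
M=\frac1P\int_{\mathbb R}Y^2(t)\exp\Big(\mathrm i\mu\Big(Pt-\int_{-\infty}^tY^2\Big)\Big)dt .
$$

Below, $\partial$ denotes a variation taken at fixed time $t$.

**Lemma 6.** *Let $L\le t_1-t_0\le2L$ and $Y_p=Y(\cdot-t_p)$. Given $\xi(t_0)$ with $\sum I_j=O(a)$, there is a solution on $[t_0,t_1]$, called an arc, with*

$$
v'(t_0)=v'(t_1)=0,\qquad v=Y_0+Y_1+O(a)\ \text{ in }C^1 .
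$$

*It is a $C^1$ function of $(t_0,t_1,\xi(t_0))$. For a variation of these data of size at most one, $\partial v=\partial(Y_0+Y_1)+O(a)$ in $C^1$. At the midpoint, $v,v'=O(a^2)$. The same holds with $Y_0$ replaced by $0$; for such an initial arc, $v(t_0)=O(a^2)$.*

*Proof.* Put $v=Y_0+Y_1+w$ with $\|w\|_\infty\le\sqrt a$, and solve (8). Since $aL\to0$, a continuity argument gives $\int c\le C$ and $f=O(a)$. By Gronwall's inequality,

$$
|\partial\xi(t)|\le C\Big(|\partial\xi(t_0)|+\int_{t_0}^t|v\,\partial v|\Big),\qquad|\partial f|\le Ca|\partial\xi| .\tag{10}
$$

The problem for $w$ is

$$
-w''+(b^2-3Y_0^2-3Y_1^2)w=fv+O(w^2+a^2),\qquad w'(t_0),\,w'(t_1)=O(a^2).
$$

The Neumann problem for the operator on the left has an inverse bounded from $L^\infty$ to $C^1$, uniformly for large $L$. Otherwise a limit of translates would give a nonzero bounded solution of one of two problems:

- $w''=b^2w$ on the line, or on a half-line with the Neumann condition;
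- $w''=(b^2-3Y^2)w$ on $[0,\infty)$ with $w'(0)=0$.

The first has none. In the second, bounded solutions of the equation are multiples of $Y'$, and $Y''(0)\neq0$.

By (10), the contraction principle gives $w=O(a)$. The linearized problem for $\partial w$ has the same operator. Its right side is $O(a)(1+\|\partial w\|_\infty)$, and its boundary data are $O(a)$, because $\partial v'(t_p)=-v''(t_p)\,\partial t_p$. The implicit function theorem gives the $C^1$ dependence, and $\partial w=O(a)$.

Finally, $b^2-c\ge b^2/4$ outside bounded neighbourhoods of the peaks. By comparison, $|v|$ decays at least at rate $b/2$ with the distance from the peaks. Since $e^{-bL/4}=a^2$, the remaining bounds follow. ∎

A *family of order $n$* is a $C^1$ family of solutions on $[0,t_n]$, parametrized by $t_n$ in an interval $J_n$ of length $L/2$, such that:

- all members have the same $\xi(0)$;
- each member consists of an initial arc and $n-1$ arcs, with nodes $0=t_0<\dots<t_n$;
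- for $1\le p\le n$, the pair $(t_{p-1},\xi(t_{p-1}))$ is a $C^1$ function of $t_p$ with derivative of norm at most $\sqrt a$.

The initial arcs with $t_1\in[5L/4,7L/4]$ form a family of order one. We write $s_p=(t_p+t_{p+1})/2$ and call $[s_{p-1},s_p]$ the $p$-th *passage*.

By Lemma 6 and (10), $\partial_{t_n}\xi=O(\sqrt a)$ up to time $s_{n-1}$. So $\xi(s_{n-1})$ varies by $O(L\sqrt a)$ over the family. By the chain rule,

$$
\xi(t)\ \text{varies by }O(La^{p/2})\text{ over the family if }t\le\min J_n-2pL .\tag{11}
$$

Suppose that, at time $s_{n-1}$,

$$
\sum_{\rm low}I_j=O(a),\qquad\sum_{\rm high}I_j=O(a^2).\tag{12}
$$

Choose one member as a *reference*. With its values at $s=s_{n-1}$, define

$$
\vartheta_j(\tau)=\phi_j(s)+2\omega_j(\tau-s),\quad\Theta(\tau)=\Phi(s)+\mu P(\tau-s),\quad\mathcal M(\tau)=\sum_{\rm low}E_j(s)\,\mathfrak m_j(\vartheta_j(\tau)).
$$

**Lemma 7.** *Assume (12), $[\tau-1,\tau+1]\subset J_n$, $\mathcal M(\tau)=0$ and $|\mathcal M'(\tau)|\ge a/C$. Then some members of the family extend to a family of order $n+1$, in which $t_n=\tau+O(L\sqrt a)$. On the $n$-th passage, $\xi=\xi^{\rm sc}+O(aL)$, where $\xi^{\rm sc}$ solves the scattering problem centred at $t_n$ with $\xi^{\rm sc}(-\infty)=\xi(s_{n-1})$. In particular, for low $j$,*

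$$
\frac{I_j(s_n)}{I_j(s_{n-1})}=1+\mathfrak m_j(\vartheta_j(\tau))+o(1),\qquad W(s_n)-W(s_{n-1})=Me^{\mathrm i\Theta(\tau)}+o(1).\tag{13}
$$

*Proof.* Let $|t_n-\tau|\le1$ and $t_{n+1}\in J_{n+1}:=\tau+[5L/4,7L/4]$. Attach the arc on $[t_n,t_{n+1}]$ that keeps $\xi$ continuous. Let $\mathcal H=\frac12(v'^2-b^2v^2)+\frac14v^4$. For $v'=0$ it is strictly monotone in $v$ near $Y(0)$. So we obtain a solution exactly when the jump $\mathcal D$ of $\mathcal H$ at $t_n$ vanishes. Since $\mathcal H'=-fvv'$ on each arc,

$$
\mathcal D=\mathcal H(s_n)-\mathcal H(s_{n-1})+\int_{s_{n-1}}^{s_n}fvv' .
$$

The identity holds with any two endpoints, so we may freeze them when differentiating. The first two terms and their variations are $O(a^2)$ by Lemma 6.

On the passage, up to errors $O(a)$ in $C^1$ on each side of $t_n$, we have $v=Y(t-t_n)$, $\partial_{t_n}v=-Y'(t-t_n)$ and $\partial_{t_{n+1}}v=0$. The jump of $\partial_{t_n}\xi$ at $t_n$ is $O(a)$. Gronwall's inequality gives

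$$
\xi-\xi^{\rm sc}=O(aL),\qquad\partial_{t_n}\xi-\partial_{t_n}\xi^{\rm sc}=O(\sqrt a),\qquad\partial_{t_{n+1}}\xi=O(a),
$$

where $\xi^{\rm sc}$ is differentiated with its incoming value fixed.

The high modes contribute $O(a^2)$ to the integral and to its variations. For a low mode of the scattering problem, integration by parts gives $\int\kappa_jq_j^2YY'=E_j(+\infty)-E_j(-\infty)$. Hence

$$
\mathcal D=\mathcal M(t_n)+O(a^{3/2}L),\quad\partial_{t_n}\mathcal D=\mathcal M'(t_n)+O(a^{3/2}L),\quad\partial_{t_{n+1}}\mathcal D=O(a^2L).\tag{14}
$$

Since $\mathcal M''=O(a)$, the equation $\mathcal D=0$ defines $t_n=\tau+O(L\sqrt a)$ as a function of $t_{n+1}\in J_{n+1}$, with derivative $O(aL)$. As $\xi(t_n)$ has bounded derivative in $t_n$, this is a family of order $n+1$. ∎

**Proof of Theorem 4.** Take no high modes and two low ones, $*$ and $\circ=(n,k)$. At $t=0$ give the mode $*$ the data of $\overline U$, and the mode $\circ$ the energy $\epsilon$. At each midpoint, $E_*+E_\circ=a+O(a^2)$. Suppose inductively that $E_*\ge\eta a/5$ there.

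Let $\vartheta_j^0$ be the zero of $\mathfrak m_j$ with positive derivative, and let $\delta>0$ be small. Since $\omega_\circ/\omega_*$ is irrational, for either sign every interval of a fixed length contains a $\tau_0$ with

$$
\vartheta_*(\tau_0)=\vartheta_*^0,\qquad\pm(\vartheta_\circ(\tau_0)-\vartheta_\circ^0)\in[\delta,2\delta]\pmod{2\pi}.
$$

Between $\tau_0$ and the nearby time at which $\vartheta_\circ=\vartheta_\circ^0$, the function $\mathcal M$ changes sign and $\mathcal M'\ge a/C$. At its zero, $E_*|\mathfrak m_*|=E_\circ|\mathfrak m_\circ|$, and $|\mathfrak m_*|+|\mathfrak m_\circ|$ is comparable with $\delta$. Hence $\delta/C\le\pm\mathfrak m_\circ\le C\delta$ there. Fix $\delta$ with $C\delta\le\eta/10$.

Apply Lemma 7 with the sign $+$ if $E_\circ<(1-\eta/2)a$ on the reference member, and with the sign $-$ otherwise. By (13), $E_\circ\le(1-\eta/4)a$ at all midpoints, so the induction continues. Moreover $E_\circ$ grows geometrically until it is close to $(1-\eta/2)a$. This takes $O(|\log\epsilon|)$ passages, each of length at most $2L$. At all later midpoints $E_\circ\ge(1-\eta)a$.

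The initial data of the families form nested nonempty compact sets. A point in their intersection gives the solution. ∎

## 5. The flux of energy between high modes

Fix a reflecting integer $D\ge100$ with $Q:=D^2\ge8(r+4)$. From now on $*$ is the only low mode. The high modes $j=0,\dots,N$ are eigenfunctions from Lemma 1 with $k_j=D^jk_0$, where $k_0$ is reflecting. Set

$$
\nu_j=\varkappa k_j^2=Q^j\nu_0,\qquad\varepsilon_j=\frac a{\nu_j},\qquad d=\frac\pi{2b},\qquad\mu=\frac{Q-1}\varkappa .
$$

For a small constant $\theta>0$, to be fixed later, we require

$$
e^{-2\theta\nu_0}\le a\le e^{-\theta\nu_0}.\tag{15}
$$

Constants do not depend on $\theta$, except in Lemma 10. The smallness required of $a$ may depend on $\theta$. By Lemma 1,

$$
\omega_j=\nu_j-\frac P{2\varkappa}-\frac{P^2+o(1)}{8\varkappa^2\nu_j},\qquad\kappa_j=\frac1\varkappa+O(\nu_j^{-1}).\tag{16}
$$

We study the tail energies $T_j=\sum_{i>j}\nu_iI_i$ for $-1\le j<N$.

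Write $X=(v,v',q_*,p_*)$, $z_j=(q_j,p_j)$ and $z=(z_0,\dots,z_N)$. Split $H=K+V$ with $K=T_{-1}$. By (16), the quartic polynomial $V$ is bounded on each complex Euclidean ball, uniformly in $N$ and $k_0$. Cauchy estimates in the Euclidean norm do not depend on the dimension.

All Hamiltonians below are holomorphic, real at real points, and even in $X$ and in each $z_j$. Let $\mathcal N$ be the class of those that vanish on $\{z=0\}$ and vanish to fourth order at the origin. It is stable under brackets with even functions. We write $\{F,H\}$ for the derivative of $F$ along the flow of $H$. A monomial in $X$ and $\zeta_j^\pm=(q_j\mp\mathrm ip_j)/\sqrt2$ is an eigenfunction of $\{\cdot,K\}$ with an eigenvalue $\mathrm i\tau$. We call $\tau$ its *frequency*.

If $\{g,H_0\}=F_1$ and $\Psi_g^s$ is the flow of $g$, Taylor's formula gives

$$
(H_0+F)\circ\Psi_g^1=H_0+F-F_1+\int_0^1\{F-(1-s)F_1,g\}\circ\Psi_g^s\,ds .\tag{17}
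$$

The next lemma is Neishtadt's averaging [23] with a frequency cutoff.

**Lemma 8.** *Fix a complex ball centred at the origin, and let $\nu=\nu_j$. On this ball there is a symplectic map $\Psi=\mathrm{id}+O(1/\nu)$, composed of flows of functions in $\mathcal N$, such that*

$$
H\circ\Psi=K+Z+R,\qquad Z=\sum_{n=0}^Q\nu^{-n}Z_n,\qquad R=O(e^{-\nu/C}).
$$

*Here $Z-V$ and $R$ belong to $\mathcal N$. Each $Z_n$ is bounded and has frequencies in $[-\nu,\nu]$. For $n<Q$, $Z_n$ is a polynomial of degree at most $2n+4$.*

*Proof.* Let $\chi$ be smooth, even, supported in $[-1,1]$ and equal to $1$ near $0$. Define $F^\flat$ and $F^\dagger$ by multiplying each monomial of $F$ by $\chi(\tau/\nu)$ and by $(1-\chi(\tau/\nu))/(\mathrm i\tau)$, respectively. These are convolutions along the flow of $K$, which preserves balls. Their kernels have $L^1$ norms at most $C$ and $C/\nu$. Also $\{F^\dagger,K\}=F-F^\flat$.

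Start on a larger ball with $Z=0$ and $R=V$. Apply (17) repeatedly with $H_0=K$, $F=Z+R$ and $g=R^\dagger$. Each time, $Z+R^\flat$ is the new $Z$ and the integral is the new $R$. The quadratic part of $V$ and its restriction to $z=0$ have frequency zero, which gives the claims about $\mathcal N$.

In the first $Q$ steps, reduce the radius by a fixed amount. Each bracket with a generating function brings a factor $1/\nu$, and the bracket of polynomials of degrees $2n+4$ and $2n'+4$ has degree $2(n+n'+1)+4$. Expanding the flows to finite order, we get the stated form of $Z$, and $R=O(\nu^{-Q})$.

In each later step, reduce the radius by $C_1/\nu$. Then $|\nabla g|\le C\|R\|/C_1$. As long as $\nabla Z$ stays bounded, $\|R\|$ is halved if $C_1$ is large. The changes of $Z$ then add up to $O(\nu^{-Q})$ and those of $\nabla Z$ to $O(\nu^{1-Q})$, so $\nabla Z$ does stay bounded. We perform $\lfloor\nu/C_1\rfloor$ such steps. ∎

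**Lemma 9.** *Let $\theta$ be small and $0\le j<N$. There are a function $G_j$ and a complex number $\gamma_j$, with $1/C\le|\gamma_j|\le C$, such that the following holds at real points where $|X|\le C$, $I_i\le C\varepsilon_i$ and $I_{i+1}\le I_i/2$ for all high $i$:*

$$
G_j=T_j+O(I_{j+1}),\qquad G_j'=\operatorname{Im}F_j+O\big(|F_j|/\nu_j+\varepsilon_j^{Q^2/8}I_{j+1}\big),\tag{18}
$$

*where*

$$
F_j=\gamma_j\,\nu_j^{2-Q}I_j^QI_{j+1}\,e^{\mathrm i(\phi_{j+1}-Q\phi_j)} .
$$

*Proof. Step 1. Definition of $G_j$.* Apply Lemma 8 with $\nu=\nu_j$ on a large fixed ball. Let $z_>=(z_i)_{i>j}$, and put

$$
R^0=R|_{z_>=0},\qquad R^1=R-R^0,\qquad B=K-T_j+Z+R^0,
$$

$$
G_j=(T_j+R^1)\circ\Psi^{-1}=H-B\circ\Psi^{-1}.
$$

Since $\nabla B=O(\nu)$, the difference $G_j-T_j$ is bounded. It is even in $z_>$ and vanishes for $z_>=0$, so it is $O(|z_>|^2)=O(I_{j+1})$. Moreover

$$
G_j'=\big(\{T_j,Z\}+\{R^1,B\}\big)\circ\Psi^{-1}.
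$$

The second bracket is $O(\nu e^{-\nu/C}I_{j+1})$. By (15), this is $O(\varepsilon_j^{Q^2/8}I_{j+1})$ when $\theta$ is small. By parity, $\Psi^{-1}$ changes each $z_i$ by $O(|z_i|/\nu)$. So it suffices to evaluate $\{T_j,Z\}$.

*Step 2. The polynomial part.* A monomial of $Z$ contributes only if its factor in $z_>$ has nonzero frequency. That frequency is a multiple of $2Q\nu$. Hence the factor in $z_0,\dots,z_j$ has frequency at least $(2Q-1)\nu$ in modulus, and therefore degree at least $2Q$.

Among $Z_0,\dots,Z_{Q-1}$, only the terms of degree $2Q+2$ in $Z_{Q-1}$ can meet these conditions. For them the frequency bound leaves only $(\zeta_j^\mp)^{2Q}(\zeta_{j+1}^\pm)^2$. These two monomials give $\operatorname{Im}F_j$.

*Step 3. The last term of $Z$.* We have

$$
\{T_j,Z_Q\}=\{K,Z_Q\}-\{K-T_j,Z_Q\}=O(\nu),
$$

by Bernstein's inequality for the first bracket and Cauchy's for the second.

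Give $z_j$ the weight $1$, and $z_i$ the weight $w_i=2Q^{i-j}$ for $i<j$. If a contributing monomial has degree $2Q-2n$ in $z_j$ with $n\ge1$, then by Step 2 its weight in the lower modes is at least $2(2n-1)\ge2n$. So every contributing monomial has weight at least $2Q$.

Put $\varrho^2=I_j+\varepsilon_j^{Q/8}$. For $i<j$ we have $\varepsilon_j\ge\varepsilon_i^{j-i+1}$ and $j-i+1\le2Q^{j-i-1}$, hence $\varrho^{-2w_i}\le\varepsilon_i^{-1/2}$. Thus the point with coordinates $X$, $\varrho^{-w_i}z_i$, $z_j/\varrho$, $z_>/|z_>|$ lies in a fixed ball. Schwarz's lemma, applied to the weighted dilation and to the dilation of $z_>$, gives

$$
\nu^{-Q}|\{T_j,Z_Q\}|\le C\nu^{1-Q}\varrho^{2Q}I_{j+1}.
$$

This is within the error allowed in (18).

*Step 4. The coefficient.* Setting $X$ and the other $z_i$ to zero commutes with all the operations above. The terms of top degree depend only on the quartic part of $V$. So $\gamma_j$ is a fixed homogeneous polynomial in $(\kappa_j,\kappa_{j+1})$. By (16), it suffices to show that the resonant coefficient of degree $2Q+2$ is nonzero in the normal form of

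$$
I+Q\tilde I+\tfrac14(q^2+\tilde q^2)^2 .
$$

This is a form of the classical fact that the gaps of Lamé's equation are open for noninteger order; see [22]. We give a direct proof.

Suppose the coefficient vanishes. Then through degree $2Q+2$ the normal form depends only on $I$ and $\tilde I$. It has the complex solutions

$$
\zeta^+=\delta e^{\mathrm it},\qquad\tilde\zeta^-=\tilde\delta e^{-\mathrm iQt},\qquad\zeta^-=\tilde\zeta^+=0 .
$$

Return to the original variables and keep the orders zero and one in $\tilde\delta$. We obtain solutions, up to $O(\delta^{2Q+2})$, of

$$
q''+q+q^3=0,\qquad\tilde q''+(Q^2+Qq^2)\tilde q=0 .
$$

Here $q$ is an odd series in $\delta e^{\mathrm it}$, which the first equation determines from its first coefficient. To this order it must equal the exact solution $\sqrt{-2}/\cos(t+t_0)$, with $t_0$ complex. Let $x=(1+e^{-2\mathrm i(t+t_0)})^{-1}$. Then $q^2=-8x(1-x)$, and $\tilde q=e^{-\mathrm iQt}\psi(x)$ with $\psi=\sum\psi_nx^n$ and $\psi_0\ne0$. The second equation becomes

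$$
(x(1-x)\psi')'-Q\psi'+2Q\psi=O(x^Q),
$$

that is,

$$
(n+1)(n+1-Q)\psi_{n+1}=(n(n+1)-2Q)\psi_n,\qquad0\le n<Q .
$$

Since $D$ is reflecting, $\psi_0,\dots,\psi_{Q-1}$ are nonzero. For $n=Q-1$ the left side vanishes and the right side does not, a contradiction. ∎

The total energy $T_{-1}$ of the high modes changes by an exponentially small amount in each passage. Over infinite time this cannot be neglected, so we need averaging with an almost sharp exponent. The use of complex time for this purpose follows Treschev [24].

**Lemma 10.** *Let $h=d-\theta/8$. There is a function $G_{-1}$ such that, along the solutions of Lemma 7 and as long as $I_{j+1}\le I_j/2$ for all high $j$,*

$$
G_{-1}=T_{-1}+O(I_0),\qquad G_{-1}'=O(e^{-2h\nu_0}I_0),
$$

$$
G_{-1}(s_n)-G_{-1}(s_{n-1})=\nu_0I_0(s_{n-1})\big(\mathfrak m_0(\vartheta_0(\tau))+o(\rho_0)\big).\tag{19}
$$

*Proof. Step 1. Averaging.* For $0\le h'\le h$, let $\mathcal K_{h'}$ be the closure of the set of points with $X=\pm(Y(t),Y'(t),0,0)$, $z=0$ and $|\operatorname{Im}t|\le h'$. It is compact, because the poles of $Y$ lie at distance $d$ from the real axis.

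Apply Lemma 8 with $\nu=\nu_0$ on a ball containing $\mathcal K_h$ in its interior. All frequencies are multiples of $2\nu_0$, so $\{Z,K\}=0$. Also $R=O(e^{-2s\nu_0})$ for some $s>0$, and we may assume that $h/s$ is an integer.

Suppose such a decomposition holds in a fixed neighbourhood of $\mathcal K_{h'}$, with $h'\ge s$. Let $R_n$ be the part of $R$ of frequency $2n\nu_0$, and let $\Xi^t$ be the flow of $Z$. On $\{z=0\}$ this is the flow of $H$. By Gronwall's inequality, for $0\le u\le s$ the maps $\Xi^{\pm\mathrm iu}$ send a smaller fixed neighbourhood of $\mathcal K_{h'-s}$ into the given one. There we define

$$
R_\pm(u)=\sum_{\pm n>0}e^{-2|n|\nu_0u}\,R_n\circ\Xi^{\pm\mathrm iu},\qquad g=-\mathrm i\int_0^s(R_+-R_-)\,du .
$$

Parseval's identity gives $|R_\pm(u)|\le(e^{4\nu_0u}-1)^{-1/2}\|R\|$, so $\|g\|\le C\|R\|$. Since $\partial_uR_\pm=\pm\mathrm i\{R_\pm,K+Z\}$,

$$
\{g,K+Z\}=R-R_0-R_+(s)-R_-(s).
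$$

Use (17) with $H_0=K+Z$ and $F=R$, and add $R_0$ to $Z$. The new remainder is $R_+(s)+R_-(s)+O(\|R\|^2)$, which is $O(e^{-2s\nu_0}\|R\|)$. The class $\mathcal N$ and the relation $\{Z,K\}=0$ are preserved. After $h/s$ steps, $R=O(e^{-2h\nu_0})$ in a fixed neighbourhood of $\mathcal K_0$.

*Step 2. Comparison with the scattering problem.* Let $\Psi$ be the total change of variables, and set $G_{-1}=H-Z\circ\Psi^{-1}$. Then $G_{-1}-K$ is a bounded element of $\mathcal N$. The function $\mathcal R=\{G_{-1},H\}=\{R,Z\}\circ\Psi^{-1}$ belongs to $\mathcal N$ and is $O(e^{-2h\nu_0})$. This proves the first two bounds.

Let $G^{(2)}$ and $\mathcal R^{(2)}$ be the parts quadratic in $z$. At $X=0$ they equal $K$ and $0$. Along the homoclinic orbit, with $z$ solving the scattering problem, $\mathcal R^{(2)}$ is the time derivative of $G^{(2)}$. Therefore

$$
\int_{\mathbb R}\mathcal R^{(2)}=\sum_j\nu_j\big(I_j^{\rm sc}(+\infty)-I_j^{\rm sc}(-\infty)\big).
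$$

On the true passage, $X$ is within $O(\sqrt a)$ of the homoclinic orbit, and $|z-z^{\rm sc}|\le CaL|z|$. Outside the passage, $\mathcal R^{(2)}$ carries the factor $|X|^2$, whose integral is $O(a)$. By Cauchy estimates, the left side of (19) differs from the last sum by

$$
O(L\sqrt a\,e^{-2h\nu_0}I_0)=O(Le^{-2d\nu_0-\theta\nu_0/4}I_0).
$$

Now $\rho_0\ge e^{-2d\nu_0}/(Ck_0)$ and $\rho_j\le Ce^{-2d\nu_j}$. So this error and the terms with $j\ge1$ are $o(\rho_0\nu_0I_0)$. The incoming phase of mode $0$ is $\vartheta_0(\tau)+O(\nu_0L\sqrt a)=\vartheta_0(\tau)+o(1)$. Hence (19) follows from (9). ∎

## 6. Proof of the cascade

We prove Theorems 2 and 3 together. For the plate we take all high modes torsional. For the beam, (2) holds with $\lambda_k=k^4$, so $\Lambda_1=\varkappa=1$, and we take any reflecting $m$ with $m^2>P$.

*Step 1. Choice of $P$ and $k_0$.* The substitution $x=\tanh bt$ shows that $M$ is a nonzero multiple of

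$$
\int_{-1}^1\Big(\frac{1+x}{1-x}\Big)^{\mathrm i\mu(\Lambda_1+b^2)/(2b)}e^{-2\mathrm i\mu bx}\,dx .
$$

This is holomorphic in $b$ near the positive axis and near the circle $|b|^2=\Lambda_1$, because the exponent is purely imaginary on both. It is positive at $b=\mathrm i\sqrt{\Lambda_1}$. So for each $D$ it vanishes for at most countably many $P$. We exclude these values, and the countably many for which $P/(\varkappa\omega_*)$ or $\varkappa/\omega_*$ is rational.

With one low mode, $\mathcal M$ has a progression of simple zeros of step $\pi/\omega_*$. Along it, $(\Theta,\vartheta_0)$ advances by the vector

$$
2\pi\Big(\frac{\mu P}{2\omega_*},\frac{\omega_0}{\omega_*}\Big).
$$

The first fraction is irrational. By Kronecker's theorem and continuity, there are an integer $n_1$ and an open interval with the following property. If $\omega_0/\omega_*$ lies in this interval modulo $1$, the first $n_1$ multiples of the vector are $\frac1{100}$-dense in the torus.

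By (16) and Weyl's theorem, $\omega_0/\omega_*$ is equidistributed modulo $1$ as $k_0$ varies. So the suitable reflecting $k_0$ have positive density, and for every small $a$ one of them satisfies (15). Hence, whenever $E_*\ge\eta a/2$, **we may prescribe both $\Theta(\tau)$ and $\vartheta_0(\tau)$ in Lemma 7 to within $1/50$.**

*Step 2. The target energies.* Fix $n_0$ with $2^{-n_0}\le a^2$ and $\varepsilon_{n_0}\le e^{-3d\nu_0}$. Divide $[0,\infty)$ into consecutive *stages* $n=n_0,n_0+1,\dots$ of lengths $\Delta_n=\varepsilon_n^{-Q(r+3)}$.

Put $\pi_j^n=2^{j-n-1}$ if $j\le n$ and $n\ge n_0$, and $\pi_j^n=0$ otherwise. When a fraction $u$ of stage $n$ has elapsed, set

$$
e_j=\begin{cases}
\varepsilon_j^r+(1-2\eta)a\big((1-u)\pi_j^{n-1}+u\,\pi_j^n\big),&j\le n,\\
\varepsilon_j^r\exp(-(1-u)\nu_j),&j=n+1,\\
\varepsilon_j^r\exp(-\nu_j),&j>n+1 .
\end{cases}
$$

Thus a packet of energy is built up in the first stage, and then advances by one mode per stage. Let $\overline T_j=\sum_{j<i\le N}e_i$. By inspection,

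$$
e_{j+1}\le2e_j,\qquad e_0\le2a^3,\qquad\sum e_j\le(1-2\eta)a+a^2,\qquad\overline T_j\le\varepsilon_{j+1}^{-r}e_{j+1}.\tag{20}
$$

In stage $n$, the quantity $|\overline T_j'|+|e_{j+1}'|$ vanishes for $j>n$. For $j\le n$ it is at most $C\varepsilon_n^{-r}e_{j+1}/\Delta_n$. Hence

$$
|\overline T_j'|+|e_{j+1}'|\le\varepsilon_j^{Q(r+2)}e_{j+1}\quad(j\ge0),\qquad|\overline T_{-1}'|+|e_0'|\le e^{-3d\nu_0}e_0 .\tag{21}
$$

At $t=0$ give the mode $*$ the data of $\overline U$, and take $\nu_jI_j=e_j$ and $\phi_j=0$ for the high modes. We shall construct families of every order on which

$$
|\nu_jI_j(t)-e_j(t)|\le\eta\,e_j(t),\qquad0\le j\le N .\tag{22}
$$

*Step 3. The induction.* Assume that, in the family of order $n$, (22) holds on $[0,s_{n-1}]$ with $\eta/2$ in place of $\eta$. By (7) and an integration by parts, every high mode satisfies

$$
\begin{gathered}
(\log I_j\pm\mathrm i\phi_j)'=\pm\mathrm i(2\omega_j+\kappa_jc)\pm\mathrm i\kappa_jc\,e^{\mp\mathrm i\phi_j},\\
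c\,e^{\pm\mathrm i\phi_j}=\Big(\frac{c\,e^{\pm\mathrm i\phi_j}}{\pm2\mathrm i\omega_j}\Big)'+O\Big(\frac{c+|c'|}{\nu_j}\Big).
\end{gathered}\tag{23}
$$

Each $\log I_j$ changes by $O(1)$ on an arc, so $f'=O(\sum E_j)=O(a)$. Hence $\int(c+|c'|)\le C$ on each arc. By (23), the high $\log I_j$ change by only $o(1)$ in a time $4L$, and so do the $\log e_j$.

This starts the induction at $n=1$. It also shows that (22) holds up to $t_{n+1}$, whichever zero we use in Lemma 7. By (20), (22) and conservation of energy, (12) holds and $\eta a/2\le E_*(s_{n-1})\le2a$. The hypotheses of Lemmas 9 and 10 hold as well. It remains to choose the zeros so as to recover the constant $\eta/2$ on $[0,s_n]$.

*Step 4. The rule for choosing the excursions.* For $0\le j<N$ put

$$
\beta_j=2(\omega_{j+1}-Q\omega_j)-\mu P=\frac{(Q-Q^{-1})P^2}{4\varkappa^2\nu_j}(1+o(1)),\qquad\ell_j=\frac{2\pi}{\beta_j}.
$$

The *windows of index $j$* are the intervals $[p\ell_j,(p+1)\ell_j]$, $p\ge0$. To each we attach the earlier time $t_\star=\max\{p-1,0\}\,\ell_j$. The windows of index $-1$ are the passages, with $t_\star=\max\{\min J_n-\ell_0,0\}$ for the $n$-th one.

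Once the family of order $n$ is built, consider the $n$-th passage, and all windows of index $j\ge0$ that begin before $\max J_n+2L$ and have not yet been treated. For each of them, let $\varsigma=\pm1$ be the sign of $\overline T_j-T_j$ at $t_\star$ on the reference member. If $j\ge0$, let also $\chi_j=\arg F_j(t_\star)-\Phi(t_\star)$ on that member, and define on the window

$$
\Gamma_j(t)=\varsigma AD^je^{-\mathrm i\chi_j}\big(1-e^{-\mathrm i\beta_jt}\big).
$$

The constant $A$ will be fixed in Step 5, independently of $\theta$.

These readings are valid for all members. Indeed $\ell_j/L\ge Q^j/(C\theta)$ for $j\ge0$. So, for small $\theta$ and for every index $j\ge-1$, (11) shows that $\xi(t_\star)$ varies by at most $a\varepsilon_{j+1}^r$ over the family. By (20), both $T_j(t_\star)/e_{j+1}(t_\star)$ and $\chi_j$ vary by $o(1)$.

The path $\Gamma=\sum_j\Gamma_j$ is continuous, and $|\Gamma'|\le CA/\nu_0$. We take $\theta$ so small that $\Gamma$ moves by at most $|M|/10$ in a time $4L$. Using Step 1, choose the $n$-th zero $\tau$ so that, to within $1/50$:

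- the argument of $Me^{\mathrm i\Theta(\tau)}$ is that of $\Gamma-W$ at $s_{n-1}$ on the reference member;
- $\vartheta_0(\tau)-\vartheta_0^\sharp$ is $0$ if the sign of the passage is $+1$, and $\pi$ otherwise.

By (13), the distances $\delta_n=|W-\Gamma|(s_n)$ satisfy $\delta_n\le\big|\delta_{n-1}-|M|\big|+|M|/4$. Hence $\delta_n\le2|M|$ for all $n$, and $W-\Gamma$ is bounded. The equations for $\Phi$ and $W$ give $e^{\mathrm i\Phi}=\big(W+e^{\mathrm i\Phi}/(\mathrm i\mu P)\big)'$. Therefore

$$
e^{\mathrm i\Phi}=\sum_j\Gamma_j'+\Upsilon',\qquad|\Upsilon|\le C,\tag{24}
$$

with $C$ independent of $A$ and $\theta$.

*Step 5. The effect of one window.* Let $j\ge0$. By (16) and (23),

$$
\big(\log F_j+O(\nu_j^{-1})\big)'=\mathrm i(\Phi'+\beta_j)+O\big((c+|c'|)/\nu_j\big).
$$

Between $t_\star$ and the end of the window there are $O(\nu_j/L)$ arcs. So the last term has $L^1$ norm $O(1/L)=o(1)$ there. Consequently, on the window,

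$$
F_j=|F_j(t_\star)|\big(g\,e^{\mathrm i\Phi}+O(\nu_j^{-1})\big),\qquad g=e^{\mathrm i\chi_j+\mathrm i\beta_jt}(1+o(1)),
$$

and the total variation of $g$ is $2\pi+o(1)$. We integrate $g$ against each term of (24) over the window.

- The term $\Gamma_j'$ gives $2\pi\mathrm i\,\varsigma AD^j(1+o(1))$.
- For $i<j$, integration by parts bounds the term $\Gamma_i'$ by $9\sup|\Gamma_i|\le18AD^i$.
- In the same way, the term $\Upsilon'$ gives at most $C$.
- For $i>j$, the term $\Gamma_i'$ gives at most $(1+o(1))\ell_jAD^i\beta_i\le7AD^{2j-i}$.

The terms with $i\ne j$ add up to at most $25AD^j/(D-1)$. The errors $O(1/\nu_j)$ have integral at most $C$. Since $D\ge100$, we can fix $A$ so large that, by (18), the increment $[G_j]$ over the window satisfies

$$
\varsigma\,[G_j]\ge|F_j(t_\star)|-C\ell_j\varepsilon_j^{Q^2/8}e_{j+1}.\tag{25}
$$

*Step 6. End of the induction.* For $-1\le j<N$ let $d_j=(G_j-\overline T_j)/e_{j+1}$. Initially $d_j=o(1)$. By (21) and Lemmas 9 and 10, as long as $|d_j|\le1$, both $d_j$ and $\log e_{j+1}$ change by $o(1)$ between $t_\star$ and the end of a window.

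Suppose that $|d_j|\ge\eta/20$ at the beginning of a window. Then $\varsigma=-\operatorname{sgn}d_j$. So $|d_j|$ is no larger at the end of the window, provided that

$$
\varsigma\,[G_j]\ge\big|[\overline T_j]\big|+\big|[e_{j+1}]\big| .\tag{26}
$$

If $j=-1$, then (19) gives $\varsigma[G_{-1}]\ge\rho_0e_0/2$. This is much larger than $Le^{-3d\nu_0}e_0$, so (26) follows from (21).

If $j\ge0$ and the window meets a stage $n\ge j$, then $e_j(t_\star)\ge\varepsilon_j^r/2$. Hence

$$
|F_j(t_\star)|\ge C^{-1}\nu_j^{1-2Q}\varepsilon_j^{rQ}e_{j+1}\ge C^{-1}a^{-2Q}\ell_j\,\varepsilon_j^{Q(r+2)}e_{j+1}.
$$

Since $Q/8\ge r+4$, (26) follows from (21) and (25).

Every other window of index $j$ lies before stage $j$, hence in $[0,\Delta_j]$. There $\overline T_j$ and $e_{j+1}$ are constant. By (25), all such windows together increase $|d_j|$ by at most $C\Delta_j\varepsilon_j^{Q^2/8}\le C\varepsilon_j^Q=o(1)$.

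It follows that $|d_j|\le\eta/10$ on $[0,s_n]$. Since $\nu_jI_j=T_{j-1}-T_j$, with $T_N=0$,

$$
|\nu_jI_j-e_j|\le\frac\eta{10}(e_j+e_{j+1})+o(e_j)\le\frac\eta2\,e_j .
$$

This closes the induction. As in the proof of Theorem 4, the nested families contain a global solution, and it satisfies (22) for all $t\ge0$.

*Step 7. Infinitely many modes.* No estimate depends on $N$. Each component is bounded in $C^2$, and $\sum_{j>J}\kappa_jq_j^2\le Ca/\nu_J$. By a diagonal argument, as $N\to\infty$ we obtain a solution of (2) that satisfies (22) for all $j$ and $t$.

On bounded time intervals, $e_j\le\exp(-\varkappa k_j^2)$ for large $j$. The eigenfunctions of Lemma 1 are $O(e^{Ck})$ on bounded complex sets. So the series defines a smooth solution $U$ with real analytic data. Moreover,

$$
|(U-\overline U)(0)|_r^2\le C\Big(a^4+\sum\nu_j^{r-2}\varepsilon_j^r\Big)\le Ca^3 .
$$

For every $K$, the lower limit of $\sum_{k_j>K}e_j(t)$ as $t\to\infty$ is at least $(1-2\eta)a$. With (22), this gives (4) with $3\eta$ in place of $\eta$, which suffices because $\eta$ is arbitrary. A relatively compact set has uniformly small tails, so the orbit is not relatively compact.

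If $t$ lies in a stage $n>n_0$, then $e_{n-1}\ge a/8$ and $t\le2\Delta_n=2(\nu_n/a)^{Q(r+3)}$. Therefore

$$
|U(t)|_s^2\ge C_s^{-1}a\,\nu_n^{s-2}\ge c_s^2\,t^{2\alpha(s-2)},\qquad\alpha=\frac1{2Q(r+3)} .
$$

Decreasing $c_s$ covers the first stage as well.

*Step 8. The upper bound.* For any solution, $c=\int U_x^2$ and $c'=-2\int U_{xx}U_t$ are bounded by conservation of energy. Every eigenvalue $\lambda$ with wave number $k$ satisfies $k^4\le C\lambda$. So, for large $\lambda$, the quantity

$$
\mathcal E=u'^2+(\lambda+k^2(c-P))u^2
$$

is comparable with $u'^2+\lambda u^2$, and $\mathcal E'=k^2c'u^2\le C\lambda^{-1/2}\mathcal E$.

Hence $\mathcal E(t)\le C\mathcal E(0)$ if $\sqrt\lambda\ge Ct$. These modes contribute at most $C|U(0)|_s^2$ to $|U(t)|_s^2$. The other modes contribute at most $C_st^{s-2}|U(t)|_2^2$. This gives the upper bound in (3), and completes the proofs of Theorems 2 and 3. ∎
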